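\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}[block]{\Large\bfseries\filcenter}{\thesection}{1em}{}
\usepackage[hidelinks]{hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cC}{\mathcal C}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

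\title{\textbf{Degree one harmonic maps from every surface of genus two}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed Riemann surface of genus two admits a harmonic map of degree one to the round two-sphere. This settles, in genus two, the existence problem left open by the work of Eells--Wood and Lemaire in the 1970s. We also determine which degrees are represented by harmonic maps on every hyperelliptic surface of genus four or of genus at least forty.
\end{abstract}

\section{Preliminaries}

Let $\Sigma$ be a closed Riemann surface of genus $g$ and let $\Sp\subset\R^3$ be the unit sphere. The energy
\[
E(v)=\int_\Sigma|dv|^2,\qquad v\in H^1(\Sigma;\Sp),
\]
depends only on the conformal structure of $\Sigma$. Its critical points are the harmonic maps, that is, the solutions of $-\Delta u=|du|^2u$. Homotopy classes of maps $\Sigma\to\Sp$ are labelled by the degree $d$, and after a reflection of the target we may take $d\ge0$.

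Eells and Wood \cite{EW} proved that a harmonic map of degree $d\ge g$ is holomorphic. In that range existence is therefore a question about meromorphic functions, and in particular no torus has a harmonic map of degree one. For $1\le d\le g-1$ their obstruction disappears, but direct minimization produces nothing new. The infimum of $E$ in degree $d$ is $8\pi d$, and only holomorphic maps attain it. For $d=1$, minimizing sequences collapse to a constant. Lemaire \cite{L1,L2} showed by minimizing among symmetric maps that, for each $d\le g-1$, \emph{some} surfaces of genus $g$ carry nonholomorphic harmonic maps of degree $d$. His surfaces are specially chosen and have reflection symmetries. This leaves the problem for a given conformal structure (see \cite{EL,HW} for surveys):
\[
\textit{Given $\Sigma$ and $1\le d\le g-1$, is there a harmonic map $\Sigma\to\Sp$ of degree $d$?}
\]
The first case is $g=2$, $d=1$. To our knowledge, there was no genus $g\ge2$ in which the answer for $d=1$ was known for all conformal structures.

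Further examples, of degree $g-1$ and again on particular surfaces, are the Gauss maps of closed or periodic surfaces of constant mean curvature, such as those of Lawson \cite{Law}, Kapouleas \cite{Kap} and Ritor\'e \cite{Rit}. On domains with boundary, Brezis and Coron \cite{BC} and Jost \cite{J} found harmonic maps in two relative homotopy classes whenever the trace is nonconstant. Guo, Huang, Huang, Lin and Wei \cite{GHHLW} recently showed that for circular traces on the disk there are no others.

Our main result answers the question in genus two.

\begin{theorem}\label{thm:two}
Every closed Riemann surface of genus two admits a harmonic map $u:\Sigma\to\Sp$ with $\deg u=1$ and $E(u)<24\pi$.
\end{theorem}

Every surface of genus two is hyperelliptic, that is, a double cover $x:\Sigma\to\C\cup\{\infty\}$ with $2g+2$ branch points. So Theorem \ref{thm:two} is contained in the following statement.

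\begin{theorem}\label{thm:main}
Let $\Sigma$ be hyperelliptic of genus $g\ge2$ and let $1\le d\le g-1$. Assume one of the following:
\begin{enumerate}
\item $d=g-1$;
\item $d=1$ and $g$ is even;
\item $g\ge40$;
\item some four branch points have a cross-ratio of modulus at least $8$.
\end{enumerate}
Then there is a nonholomorphic harmonic map $u:\Sigma\to\Sp$ of degree $d$ with $E(u)<8\pi(g+1)$.
\end{theorem}

\begin{corollary}\label{cor:all}
Let $\Sigma$ be any surface of genus two, or a hyperelliptic surface of genus $g=4$ or $g\ge40$. Then an integer $d$ is the degree of a harmonic map $\Sigma\to\Sp$ unless $|d|=g$ and $g$ is odd. In that case no such map exists.
\end{corollary}

The proof adapts the idea by which Ziener \cite{Z} constructed a nonconstant weakly harmonic map with constant trace on the three-ball. He imposes a half-turn symmetry on domain and target simultaneously. Together with a topological constraint, this forces the values of a map on the fixed set, and collapse to a constant then costs more than topology alone requires. A competitor below that cost makes the weak limit of a minimizing sequence nonconstant, and local rotations of the target show that the limit is harmonic. For us, the half-turn of the domain is the hyperelliptic involution $\sigma$. Its fixed set $W$ consists of the $2g+2$ Weierstrass points.

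We identify $\Sp$ with $\C\cup\{\infty\}$ by $w=(v_1+iv_2)/(1+v_3)$. Then $e_3$ and $-e_3$ become $0$ and $\infty$, and the half-turn $R(v_1,v_2,v_3)=(-v_1,-v_2,v_3)$ becomes $w\mapsto-w$. The maps $w\mapsto\bar w$ and $w\mapsto1/w$ are isometries commuting with $R$. For a form $\alpha=a\,dz$ or $a\,d\bar z$ we write $|\alpha|^2$ for the area density $|a|^2dA(z)$. With this notation,
\begin{equation}\label{eq:energy}
E(v)=8\int_\Sigma\frac{|\partial w|^2+|\db w|^2}{(1+|w|^2)^2}=8\pi\bigl(\deg v+2E''(v)\bigr),\qquad
E''(v):=\frac1\pi\int_\Sigma\frac{|\db w|^2}{(1+|w|^2)^2}.
\end{equation}

We call $v:\Sigma\to\Sp$ \emph{symmetric} if it is Lipschitz and $v\circ\sigma=R\circ v$. Such a map sends each $p\in W$ to $e_3$ or to $-e_3$, and we call $p$ a \emph{north point} or a \emph{south point} of $v$ accordingly. Let $n(v)$ be the number of south points. For integers $d,s$ with
\begin{equation}\label{eq:ds}
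d\ge1,\qquad d+2\le s\le g+1,\qquad s\equiv d\pmod2,
\end{equation}
put $I_s=[s,2g+2-s]$ and define the admissible class
\[
\cC(d,s)=\{v\text{ symmetric}:\ \deg v=d,\ n(v)\in I_s\},\qquad m(d,s)=\inf_{\cC(d,s)}E.
\]
Thus each pole is the image of at least $s$ Weierstrass points. In genus two we use $\cC(1,3)$, where three of them go to each pole.

In Section \ref{sec:lower} we show that collapse to a constant costs at least $8\pi s$, whereas the degree accounts only for $8\pi d$. In Section \ref{sec:comp} we construct competitors with energy below $8\pi s$. The first of them is explicit, and its energy is estimated by averaging over dilations of the target. Unlike in \cite{Z}, a nonconstant limit is not enough here, because the degree must survive as well. In Section \ref{sec:main} we show that a lost bubble could be reattached at a suitable Weierstrass point with a strict gain, which contradicts minimality. That step combines the insertion argument of \cite{BC,J} with the count of zeros in \cite{EW}.

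\section{Lower bound}\label{sec:lower}

An \emph{adapted coordinate} at $p\in W$ is a holomorphic coordinate $t$ with $t(p)=0$ and $t\circ\sigma=-t$. We write $D_r=\{|t|<r\}$. The first two lemmas are the counterparts of \cite[Lemmas 2.1 and 2.2]{Z}.

\begin{lemma}\label{lem:parity}
Every symmetric map satisfies $\deg v\equiv n(v)\pmod2$.
\end{lemma}

\begin{proof}
Approximate $v$ uniformly by a smooth map $\tilde v$ and normalize $\tilde v+R\circ\tilde v\circ\sigma$. This preserves the degree and the values on $W$, so we may assume that $v$ is smooth. Near each south point replace $1/w$ by $\chi t+(1-\chi)/w$, where $t$ is adapted and $\chi$ is a radial cutoff with small support, equal to one near $t=0$. The new map is symmetric and homotopic to the old one, and its south points are regular preimages of $\infty$. Near the north points the value $\infty$ is not taken.

On $\Sigma\setminus W$ the involution acts freely. Symmetric maps there are sections of a sphere bundle over $(\Sigma\setminus W)/\sigma$, and the constant $\infty$ is one such section. By transversality, a small symmetric perturbation supported away from $W$ makes $\infty$ a regular value. Its preimage then consists of the $n(v)$ south points and of pairs $\{q,\sigma q\}$.
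\end{proof}

\begin{lemma}\label{lem:disk}
If $p$ is a south point of a symmetric map $v$, then in an adapted coordinate
\[
\int_{D_r}|dv|^2\ge2\int_0^{2\pi}\bigl(1+v_3(re^{i\varphi})\bigr)\,d\varphi .
\]
At a north point the same inequality holds with $-v_3$ in place of $v_3$.
\end{lemma}

\begin{proof}
We recall the argument from \cite{Z}. The components $v_1,v_2$ are odd, so they have mean zero on each circle $|t|=\varrho$. Wirtinger's inequality gives $\int|\partial_\varphi v|^2d\varphi\ge\int(1-v_3^2)\,d\varphi$. Also $|\partial_\varrho v_3|\le(1-v_3^2)^{1/2}|\partial_\varrho v|$, since $|v|=1$. Hence
\[
\int_{D_r}|dv|^2\ge\int_0^{2\pi}\!\!\int_0^r\Bigl(\varrho|\partial_\varrho v|^2+\frac{1-v_3^2}{\varrho}\Bigr)d\varrho\,d\varphi
\ge2\int_0^{2\pi}\!\!\int_0^r|\partial_\varrho v_3|\,d\varrho\,d\varphi ,
\]
and both claims follow from the value of $v_3(0)$.
\end{proof}

For fixed $d$ and $s$ we measure how far a symmetric map is from $\cC(d,s)$ by
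\[
b(v)=\max\bigl\{|d-\deg v|,\ \dist(n(v),I_s)\bigr\}.
\]

\begin{proposition}\label{prop:lower}
Suppose that $v_j\in\cC(d,s)$ converge weakly in $H^1$ to a Lipschitz map $u$. Then $u$ is symmetric and
\[
\liminf_{j\to\infty}E(v_j)\ge E(u)+8\pi\,b(u).
\]
In particular, if $u$ is constant, then $\liminf_jE(v_j)\ge8\pi s$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $E(v_j)$ tends to its lower limit $L$, the maps converge almost everywhere, and $v_j|_W$ does not depend on $j$. The symmetry passes to $u$.

The two quantities $E(v)\pm8\pi\deg v$ are, in some order, the integrals $\frac12\int|dv\pm v\times*dv|^2$. The forms $dv_j\pm v_j\times*dv_j$ converge weakly in $L^2$ to $du\pm u\times*du$. Lower semicontinuity therefore gives $L\pm8\pi d\ge E(u)\pm8\pi\deg u$, that is,
\[
L\ge E(u)+8\pi|d-\deg u|.
\]

Next let $Z=\{p\in W:v_j(p)\ne u(p)\}$. Then $\#Z\ge\dist(n(u),I_s)$. Place disjoint adapted disks of radius $r$ around the points of $Z$. The traces of $v_j$ on their boundaries converge in $L^2$ to those of $u$. By Lemma \ref{lem:disk}, each disk carries energy at least $8\pi-O(r)$ in the limit. Using lower semicontinuity outside the disks and letting $r\downarrow0$, we obtain $L\ge E(u)+8\pi\,\#Z$.

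Finally, a constant symmetric map has $n(u)\in\{0,2g+2\}$, so $b(u)\ge s$.
\end{proof}

\section{Competitors}\label{sec:comp}

\begin{proposition}\label{prop:product}
If $1\le d\le g-1$ and $d\equiv g+1\pmod2$, then $m(d,g+1)<8\pi(g+1)$.
\end{proposition}

\begin{proof}
Choose $x$ so that all branch points are finite, and write $\Sigma$ as $y^2=\prod_a(x-a)$. Put $k=(g+1+d)/2$ and $l=(g+1-d)/2$, so that $k,l\ge1$. Divide the branch points into sets $A_0,A_\infty$ of size $k$ and sets $B_0,B_\infty$ of size $l$. The division will be chosen at the end. Define
\[
f=\frac{\prod_{a\in A_0}(x-a)}{\prod_{a\in A_\infty}(x-a)},\qquad
h=\frac{\prod_{a\in B_0}(x-a)}{\prod_{a\in B_\infty}(x-a)},\qquad
H=\frac{y}{\prod_{a\in A_\infty\cup B_\infty}(x-a)} .
\]
The meromorphic function $H$ is odd under $\sigma$, has degree $g+1$, and satisfies $H^2=fh$. Our competitors are the maps $\lambda w$ with $\lambda>0$, where
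\begin{equation}\label{eq:trial}
w=H\,\frac{\bar h}{|h|},\qquad\text{so that}\qquad w^2=f\bar h,\quad|w|=|H|.
\end{equation}
The function $w$ is odd, and away from $W$ it is smooth, finite and nonzero. In an adapted coordinate at a point over $A_0$, $A_\infty$, $B_0$ or $B_\infty$, it equals a smooth nonvanishing function times $t$, $1/t$, $\bar t$ or $1/\bar t$, respectively. So $\lambda w$ is a smooth symmetric map with $g+1$ south points and degree $k-l=d$. Thus $\lambda w\in\cC(d,g+1)$.

Let $\alpha=df/2f$ and $\beta=dh/2h$. Then $\partial w=w\alpha$, $\db w=w\bar\beta$ and $dH=H(\alpha+\beta)$. Since $E(\lambda H)=8\pi(g+1)$, formula \eqref{eq:energy} gives
\[
E(\lambda w)-8\pi(g+1)=-16\int_\Sigma\frac{\lambda^2|H|^2}{(1+\lambda^2|H|^2)^2}\re(\alpha\bar\beta),
\]
where $2\re(\alpha\bar\beta)$ denotes the density $|\alpha+\beta|^2-|\alpha|^2-|\beta|^2$. This density is integrable, because $\alpha$ and $\beta$ have simple poles on disjoint sets. Moreover,
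\[
\int_0^\infty\frac{\lambda^2r^2}{(1+\lambda^2r^2)^2}\frac{d\lambda}\lambda=\frac12\qquad\text{for every }r>0.
\]
We apply Fubini's theorem, recall that $x$ has degree two, and integrate by parts. The result is
\begin{align}
\int_0^\infty\bigl(E(\lambda w)-8\pi(g+1)\bigr)\frac{d\lambda}\lambda
&=-4\int_\C\nabla\log|f|\cdot\nabla\log|h|\,dA\notag\\
&=8\pi\Bigl(\sum_{a\in B_0}\log|f(a)|-\sum_{a\in B_\infty}\log|f(a)|\Bigr).\label{eq:average}
\end{align}
It suffices to make the right-hand side negative.

There are four distinct branch points $a,a',c,c'$ with $\mu(a)\ne\mu(a')$, where $\mu(z)=|z-c|/|z-c'|$. Indeed, this condition is M\"obius invariant, so we may test it with $c'$ sent to infinity. If it always failed, the remaining $2g+1\ge5$ branch points would be mutually equidistant in the plane.

Choose a set $A$ of $2k$ branch points which contains $a,a'$ and omits $c,c'$. Let $A_\infty$ consist of $k$ points of $A$ where $\mu$ is largest, and put $A_0=A\setminus A_\infty$. Then
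\[
\frac{|f(c)|}{|f(c')|}=\frac{\prod_{A_0}\mu}{\prod_{A_\infty}\mu}<1 .
\]
So $|f|$ is not constant on the $2l$ branch points outside $A$. Let $B_\infty$ consist of $l$ of them where $|f|$ is largest, and let $B_0$ be the others. Then \eqref{eq:average} is negative, and hence $E(\lambda w)<8\pi(g+1)$ for some $\lambda$.
\end{proof}

\begin{remark}
As $\lambda\to0$ or $\lambda\to\infty$, the maps $\lambda w$ collapse to a constant with $k$ positive and $l$ negative bubbles, and their energy tends to the threshold of Proposition \ref{prop:lower}. Identity \eqref{eq:average} says that the total deviation from this threshold is a Coulomb interaction between the two groups of branch points. Exchanging $B_0$ and $B_\infty$ reverses its sign. This is why no information on the conformal structure is needed.
\end{remark}

For smaller values of $s$ we need another competitor. We first record a symmetric form of the insertion of a sphere used in \cite{BC,J}.

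\begin{lemma}\label{lem:insert}
Let $v$ be symmetric, $p\in W$ and $\eta>0$. There are symmetric maps $v^+$ and $v^-$ which agree with $v$ on $W\setminus\{p\}$, send $p$ to the opposite pole, and satisfy
\[
\deg v^\pm=\deg v\pm1,\qquad E(v^\pm)<E(v)+8\pi+\eta .
\]
If $v$ is smooth near $p$ and $\db v(p)\ne0$, then $v^+$ can be chosen with $E(v^+)<E(v)+8\pi$. The same holds for $v^-$ if $\partial v(p)\ne0$.
\end{lemma}

\begin{proof}
Using the isometries $w\mapsto\bar w$ and $w\mapsto1/w$, we only need to treat $v^+$ in the case $w(p)=0$. Take an adapted coordinate, a constant $c\ne0$ and a small $r>0$, and set
\[
w^+=w+c\Bigl(\frac{r^2}t-\bar t\Bigr)\quad\text{in }D_r,\qquad w^+=w\quad\text{elsewhere}.
\]
This is a symmetric map. In $D_r$ it has exactly one preimage of $\infty$, of local degree $+1$, while $w$ has none. So the degree increases by one, and by \eqref{eq:energy}
\[
E(v^+)-E(v)-8\pi=16\pi\bigl(E''(v^+)-E''(v)\bigr).
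\]
In $D_r\setminus\{0\}$ we have $w^+_{\bar t}=w_{\bar t}-c$. For $c=1$ the right-hand side is therefore $O(r^2)$, which proves the first claim. For the second, take $c=w_{\bar t}(0)$. Then $D_r$ contributes $O(r^4)$ to $E''(v^+)$ and $|c|^2r^2+o(r^2)$ to $E''(v)$.
\end{proof}

\begin{proposition}\label{prop:second}
Let the branch points be $0,\infty,a_1,\dots,a_{2g}$, where $|a_1|\le\dots\le|a_{2g}|$. Suppose that $1\le k\le g$ and
\begin{equation}\label{eq:spread}
\log\frac{|a_{2k}|}{|a_1|}>1 .
\end{equation}
Then $m(d,s)<8\pi s$ for all $d,s$ as in \eqref{eq:ds} with $s+d\ge2k$.
\end{proposition}

\begin{proof}
Rescale so that $|a_1|=1$, and write $\Sigma$ as $y^2=x\prod_{i=1}^{2g}(1-x/a_i)$. Let $p_0$ be the point over $0$ and let $P$ be the set of points over $a_1,\dots,a_k$. At $p_0$ we use the adapted coordinate $T$ with $T^2=x$ and $y=T+O(T^3)$. We construct an odd function with an antiholomorphic pole at $p_0$ and at most holomorphic poles on $P$. The competitor will be a small multiple of it.

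Consider the odd meromorphic forms
\[
\theta=-\frac{q(x)\,dx}{2xy},\qquad q\text{ a polynomial},\quad\deg q\le g,\quad q(0)=1,\quad q(a_1)=\dots=q(a_k)=0 .
\]
They vanish on $P$. Their only pole is at $p_0$, where $\theta-d(1/T)$ is holomorphic. They form a nonempty affine space over the space $V$ of holomorphic one-forms vanishing on $P$.

Let $\chi$ be a cutoff which is radial in $T$ and equal to one near $p_0$. Choose $\theta$ so that the smooth form $\gamma=\theta-\partial(\chi/T)$ is $L^2$-orthogonal to $V$. By Serre duality, $H^1(\Sigma,\mathcal O(P))\cong V^*$, this is exactly the condition for solving $\db\zeta=\bar\gamma$ on $\Sigma\setminus P$ with $\zeta$ smooth up to simple holomorphic poles on $P$. Replace $\zeta$ by its odd part and put $w=\chi/\bar T+\zeta$. Then $w$ is odd and
\[
\db w=\bar\theta\qquad\text{on }\Sigma\setminus(P\cup\{p_0\}).
\]
Let $1/t$ be the odd primitive of $\theta$ near $p_0$. Then $t=T+O(T^3)$ is an adapted coordinate, and near $p_0$
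\[
w=\frac1{\bar t}+G(t),\qquad G\text{ holomorphic},\qquad G(t)=\kappa t+O(t^3).
\]

We claim that $\kappa>0$. We have $|\theta|^2=\frac i2\theta\wedge\bar\theta=-\frac i2d(w\theta)$, and $w\theta$ is smooth across $P$. Stokes' theorem gives, for small $\delta$,
\begin{equation}\label{eq:stokes}
\frac1\pi\int_{\Sigma\setminus\{|t|<\delta\}}|\theta|^2=\delta^{-2}+\kappa,\qquad
\frac1\pi\int_{\Sigma\setminus\{|T|<\delta\}}|\theta|^2=\delta^{-2}+\kappa+O(\delta^2).
\end{equation}
In particular $\kappa$ is real. In the variable $x$, the second left-hand side equals $\int_{\delta^2}^\infty\Phi(\varrho)\varrho^{-2}d\varrho$, where $\Phi(\varrho)$ is the mean of $|q|^2/\prod_i|1-x/a_i|$ over $|x|=\varrho$. Put $M_i=\max\{1,\varrho/|a_i|\}$. Jensen's inequality and Jensen's formula give
\[
\Phi(\varrho)\ge\frac{\prod_{i\le k}M_i^2}{\prod_{i\le2g}M_i}=\frac{\prod_{i\le k}M_i}{\prod_{i>k}M_i}.
\]
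For $\varrho\le|a_{2k}|$ we have $M_i=1$ when $i\ge2k$, and $M_i\ge M_{i+k-1}$ when $2\le i\le k$. So $\Phi(\varrho)\ge M_1=\max\{1,\varrho\}$ in this range. Integrating and letting $\delta\downarrow0$ in \eqref{eq:stokes}, we get $\kappa\ge\log|a_{2k}|-1>0$.

Now fix $\delta$ so small that $|1+\bar tG(t)|^2\ge1+\frac32\kappa|t|^2$ for $|t|\le\delta$. Since $\theta=-dt/t^2$ there, the first identity in \eqref{eq:stokes} yields
\begin{align*}
E''(\eps w)&\le\frac1\pi\int_{|t|<\delta}\frac{\eps^2\,dA(t)}{\bigl((1+\frac32\kappa\eps^2)|t|^2+\eps^2\bigr)^2}+\eps^2(\delta^{-2}+\kappa)\\
&=\frac1{1+\eps^2(\delta^{-2}+\frac32\kappa)}+\eps^2(\delta^{-2}+\kappa)
=1-\frac\kappa2\eps^2+O(\eps^4).
\end{align*}
Fix $\eps>0$ with $E''(\eps w)<1$. If $w$ has a pole at exactly $j\le k$ points of $P$, then $\eps w$ is a smooth symmetric map of degree $j-1$ with $j+1$ south points. By \eqref{eq:energy}, its energy is less than $8\pi(j+1)$.

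Finally, apply Lemma \ref{lem:insert} with small $\eta$ at $s-j-1$ north points. Use the plus sign $(s+d)/2-j$ times and the minus sign $(s-d)/2-1$ times; both numbers are nonnegative. The resulting map lies in $\cC(d,s)$ and has energy less than $8\pi s$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

The first lemma is the rotation argument of \cite[Section 4]{Z} in our setting.

\begin{lemma}\label{lem:harmonic}
Every weak $H^1$ limit $u$ of a minimizing sequence $(v_j)$ in $\cC(d,s)$ is a smooth harmonic map.
\end{lemma}

\begin{proof}
Let $\psi:\Sigma\to\R^3$ be smooth with $\psi\circ\sigma=R\psi$. Define a field of rotations $Q_\tau$ by $\partial_\tau Q_\tau\xi=\psi\times Q_\tau\xi$ for $\xi\in\R^3$, with $Q_0=\mathrm{Id}$. Then $Q_\tau\circ\sigma=RQ_\tau R^{-1}$, so $\tau\mapsto Q_\tau v_j$ is a homotopy through symmetric maps. In particular it stays in $\cC(d,s)$. The difference
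\[
E(Q_\tau v)-E(v)=\int_\Sigma2\langle dv,Q_\tau^{-1}(dQ_\tau)v\rangle+|(dQ_\tau)v|^2
\]
is continuous under weak $H^1$ convergence of $v$. Since $E(v_j)\to m(d,s)$, it follows that $E(Q_\tau u)\ge E(u)$ for all $\tau$. Differentiating at $\tau=0$, we find
\[
\int_\Sigma\langle u\times du,d\psi\rangle=0 .
\]
If instead $\psi\circ\sigma=-R\psi$, the integrand changes sign under $\sigma$, and the integral vanishes again. Every $\psi$ is a sum of fields of these two kinds. Hence $u$ is weakly harmonic, and it is smooth by H\'elein's regularity theorem for surfaces \cite{H}.
\end{proof}

\begin{lemma}\label{lem:count}
Let $u$ be a symmetric harmonic map which is neither holomorphic nor antiholomorphic. Then $\partial u$ vanishes at no more than $g-1+\deg u$ points of $W$, and $\db u$ vanishes at no more than $g-1-\deg u$ points of $W$.
\end{lemma}

\begin{proof}
Let $K$ be the canonical bundle of $\Sigma$. Harmonicity says that $\partial u$ is a holomorphic section of the line bundle $K\otimes u^*T\Sp$. Since $\partial u\not\equiv0$, its zeros are isolated and their orders add up to $2g-2+2\deg u$; see \cite{EW,SY}. Near a zero of order $\nu$ it is $t^\nu$ times a smooth nonvanishing factor.

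At $p\in W$ use an adapted coordinate, and the chart $w$ or $1/w$ on the target. In these charts $u$ is odd, so its $t$-derivative is even and $\nu$ is even. Each zero in $W$ therefore counts at least twice. This proves the first bound, and the second follows by applying it to $\bar w$.
\end{proof}

\begin{proposition}\label{prop:attained}
Let $d,s$ be as in \eqref{eq:ds}, and suppose that $s=d+2$ or $s+d\le g+2$. If $m(d,s)<8\pi s$, then $m(d,s)$ is attained by a nonholomorphic harmonic map.
\end{proposition}

\begin{proof}
Write $m=m(d,s)$. We first show that
\begin{equation}\label{eq:upper}
m\le E(v)+8\pi\,b(v)\qquad\text{for every symmetric }v.
\end{equation}
If $b(v)=0$, then $v\in\cC(d,s)$. Otherwise use Lemma \ref{lem:insert} to move $\deg v$ one step towards $d$ and $n(v)$ one step towards $g+1$. If one of them already has that value, move it in either direction. This lowers $b$ when $b(v)\ge2$. When $b(v)=1$, Lemma \ref{lem:parity} shows that $d-\deg v$ and $n(v)-s$ are both odd, so the new map lies in $\cC(d,s)$. Induction and $\eta\downarrow0$ give \eqref{eq:upper}.

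Let $u$ be the weak limit of a minimizing sequence. By Lemma \ref{lem:harmonic} and Proposition \ref{prop:lower}, it is a nonconstant symmetric harmonic map with
\begin{equation}\label{eq:lower}
E(u)+8\pi\,b(u)\le m<8\pi s\le8\pi(g+1).
\end{equation}
A nonconstant odd meromorphic function has a zero or a pole at each of the $2g+2$ Weierstrass points. Its degree is thus at least $g+1$, and its energy is at least $8\pi(g+1)$. So $u$ is neither holomorphic nor antiholomorphic.

Composing with $w\mapsto\bar w$ and $w\mapsto1/w$ if necessary, we may assume that
\[
d_0:=\deg u\ge0,\qquad n_0:=n(u)\le g+1 .
\]
These changes do not increase $b(u)$, so \eqref{eq:lower} remains true. Now $b:=b(u)=\max\{|d-d_0|,s-n_0\}$, and by Lemma \ref{lem:parity}
\begin{equation}\label{eq:par}
b\equiv d-d_0\equiv s-n_0\pmod2 .
\end{equation}
If $b=0$, then $u$ is the required minimizer. Suppose that $b\ge1$. We will find a symmetric map $v$ with
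\begin{equation}\label{eq:gain}
b(v)\le b-1,\qquad E(v)<E(u)+8\pi .
\end{equation}
Then \eqref{eq:upper} gives $m<E(u)+8\pi b$, which contradicts \eqref{eq:lower}.

An insertion at a north point always leads to $\dist(n_0+1,I_s)\le b-1$. This is clear unless $n_0=s=g+1$, and in that case $b\ge2$ by \eqref{eq:par}. We distinguish three cases.

\emph{Case 1: $d_0\ne d+b$.} By \eqref{eq:par}, $|d-(d_0+1)|\le b-1$. The map $u$ has at least $g+1>g-1-d_0$ north points, so by Lemma \ref{lem:count} we have $\db u\ne0$ at one of them. The map $v=u^+$ given by Lemma \ref{lem:insert} at that point satisfies \eqref{eq:gain}.

\emph{Case 2: $d_0=d+b$ and $s-n_0<b$.} By \eqref{eq:par}, $s-n_0\le b-2$, so also $\dist(n_0-1,I_s)\le b-1$. We may thus insert at any point of $W$. From \eqref{eq:lower} and $E(u)\ge8\pi d_0$ we have $d_0\le g$, so $g-1+d_0<2g+2$. Hence $\partial u\ne0$ at some point of $W$, and we take $v=u^-$ there.

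\emph{Case 3: $d_0=d+b$ and $n_0=s-b$.} Here \eqref{eq:lower} gives $s>d_0+b\ge d+2$. By assumption we must then have $s+d\le g+2$. The number of north points is therefore
\[
2g+2-s+b\ge g+d+b>g-1+d_0 .
\]
So $\partial u\ne0$ at some north point, and we take $v=u^-$ there.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:two} and \ref{thm:main}]
In cases (i) and (ii) take $s=g+1$. Proposition \ref{prop:product} gives $m(d,s)<8\pi s$. We have $s=d+2$ in case (i) and $s+d=g+2$ in case (ii), so Proposition \ref{prop:attained} applies. For $g=2$ this proves Theorem \ref{thm:two}.

In cases (iii) and (iv) we first find a coordinate $x$, as in Proposition \ref{prop:second}, for which
\begin{equation}\label{eq:median}
\log\frac{|a_{g+1}|}{|a_1|}>1 .
\end{equation}
In case (iii), send one branch point to $\infty$, and move a closest pair among the others to $0$ and $a_1=1$. The disks of radius $1/2$ about $0,a_1,\dots,a_{g+1}$ are disjoint and lie in the disk of radius $|a_{g+1}|+1/2$ about $0$. Comparing areas gives $(2|a_{g+1}|+1)^2\ge g+2\ge42$. Hence $|a_{g+1}|>2.74$, and \eqref{eq:median} holds.

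In case (iv), send two of the four branch points to $0$ and $\infty$, so that the cross-ratio becomes the quotient of the other two. Then
\[
\frac{|a_{g+1}|}{|a_1|}\cdot\frac{|a_{2g}|}{|a_g|}\ge\frac{|a_{2g}|}{|a_1|}\ge8 .
\]
One of the two factors on the left is at least $\sqrt8$, and the substitution $x\mapsto1/x$ exchanges them. This gives \eqref{eq:median} again.

Put $k=\lfloor g/2\rfloor+1$. Then $k\le g$ and $g+1\le2k\le g+2$, so \eqref{eq:spread} holds. Let
\[
s=\max\{d+2,\ 2k-d\}.
\]
Then \eqref{eq:ds} is satisfied and $s+d\ge2k$, so $m(d,s)<8\pi s$ by Proposition \ref{prop:second}. Moreover, either $s=d+2$ or $s+d=2k\le g+2$. Proposition \ref{prop:attained} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
We may assume that $d\ge0$ and that all branch points are finite. For even $d$ take $x^{d/2}$. For $d\in\{g+1,g+2\}$ take $y/\prod(x-a)$, with the product over $d$ branch points. Adding terms $1/(x-c)$ with distinct generic $c$ raises the degree in steps of two, which covers all $d\ge g+1$. Odd $d\le g-1$ is covered by Theorem \ref{thm:main}: use (i) for $g=2$, (i) and (ii) for $g=4$, and (iii) for $g\ge40$.

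There remains the case $d=g$ odd, where nonexistence is due to Eells and Wood \cite{EW}. A harmonic map of degree $g$ is a meromorphic function $F$, which we may assume to be finite on $W$. Then $F-F\circ\sigma$ has at most $2g$ poles and at least $2g+2$ zeros, so it vanishes identically. Thus $F$ factors through $x$ and has even degree.
\end{proof}

\begin{remark}
We do not answer the question of Section 1 for every surface. Among hyperelliptic surfaces, Theorem \ref{thm:main} confines any exception to the genera $3\le g\le39$, and by (iv) to a compact subset of the moduli space in each of them. The first case we leave open is $g=3$, $d=1$, where the only missing ingredient is the inequality $m(1,3)<24\pi$. The method does not apply to surfaces without symmetries.
\end{remark}

\noindent\textbf{AI Disclosure.} This paper, including its proofs, was written by an AI system.

\end{document}
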